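\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem,microtype}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.5em,itemsep=3pt}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bm}{\mathbf m}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\bd}{bd}
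\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ind}{Ind}
\title[Jannsen's conjecture for abelian varieties]{Jannsen's vanishing conjecture and Selmer groups of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Jannsen conjectured that the second Galois cohomology group, with restricted ramification, of $H^i(\overline X,\Ql(r))$ vanishes when $r>i+1$. The case $i=0$ is a theorem of Soul\'e. We prove the case $i=1$ for every smooth projective variety over a number field and every prime $\ell$. Consequently, for an abelian variety $A$ over a number field $K$ and $n\geq2$, the Bloch--Kato Selmer group of $V_\ell A(-n)$ is zero, and that of $V_\ell A(n)$ has dimension $[K:\Q]\dim A$. No modularity, complex multiplication or reduction hypothesis is needed. The proof converts a nonzero cohomology class into a linear relation among the prime factors of the values of a random function on a curve, and shows that these factors are too nearly independent to satisfy it.
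\end{abstract}
\maketitle

\section{Introduction}
For an $\ell$-adic Galois representation of a number field, the Euler characteristic formula bounds the dimension of $H^1$ from below, and the excess is the dimension of $H^2$. By duality, the same group governs a Selmer group of the dual representation. Over a global function field, its vanishing usually follows from a comparison of Frobenius weights. A number field has no global Frobenius, and it is a basic question whether the weight of a geometric representation still forces vanishing.

Jannsen made the expectation precise in \cite[Conjecture 1]{Jannsen}. Let $X$ be smooth and projective over a number field $K$. Let $S$ be a finite set of places containing the archimedean places, those above $\ell$, and those of bad reduction, and let $G_{K,S}$ be the Galois group of the maximal extension unramified outside $S$. The first of the two ranges in his conjecture is
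\begin{equation}\label{eq:jannsen}
 H^2\bigl(G_{K,S},H^i(\overline X,\Ql(r))\bigr)=0\qquad(r>i+1).
\end{equation}
For $i=0$ this is Soul\'e's theorem \cite{Soule}, which rests on the finiteness of the even $K$-groups of rings of integers.

For $i=1$, the published results come from Iwasawa theory. Wingberg treated elliptic curves with complex multiplication at regular primes \cite{Wingberg}; see Bars \cite{Bars} for Hecke characters. Kato's Euler system gives the vanishing for a modular form and a fixed $\ell$ outside an unspecified finite set of twists \cite{Kato}. In these approaches, an individual twist is tied to the nonvanishing of an $\ell$-adic $L$-value outside the range of interpolation. The corresponding finiteness is a hypothesis in Kings's work on the Tamagawa number conjecture \cite{Kings}. Automorphy lifting gives vanishing theorems of a different kind, for adjoint representations; see \cite{AHTW} for a recent one. We prove \eqref{eq:jannsen} for $i=1$ without restriction on $X$, $K$, $\ell$ or $r$.

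\medskip
\noindent\textit{Conventions.}
Let $f:U\to\operatorname{Spec}L$ be a variety over a number field, and let $\mathcal F$ be a $\Ql$-sheaf that extends to a model. We write $H^i(U,\mathcal F)$ and $H^i_c(U,\mathcal F)$ for the direct limits, over $S$, of the cohomology of $\operatorname{Spec}\mathcal O_{L,S}$ with coefficients in $Rf_*\mathcal F$ and $Rf_!\mathcal F$. Thus $H^1(L,\Ql(1))=L^\times\otimes\Ql$. For a Galois module with no constituent of weight $-2$, the transition maps are isomorphisms. We fix an embedding $\Ql\subset\C$, and a subscript $\C$ denotes extension of scalars. Multiplicative groups are written additively after tensoring with a field. Finally, $H^1_f$ is the Selmer group of Bloch and Kato \cite{BK}.

\begin{theorem}\label{thm:main}
Let $A$ be an abelian variety over a number field $K$, let $\ell$ be any prime, and let $n\geq2$.
\begin{enumerate}
\item $H^2(G_{K,S},V_\ell A(n))=0$.
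\item $H^1_f(K,V_\ell A(n))=H^1(G_{K,S},V_\ell A(n))$ has dimension $[K:\Q]\dim A$.
\item $H^1_f(K,V_\ell A(-n))=0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:jannsen}
Statement \eqref{eq:jannsen} holds for $i=1$ and every $X$. It holds for every $i$ when $X$ is a curve.
\end{corollary}

Bloch and Kato predict that $\dim H^1_f(K,V_\ell A(j))$ is the order of $L(A,s)$ at $s=1-j$. Part (iii) is this prediction at all integers $s\geq3$. Part (ii) is the prediction at all integers $s\leq-1$, where the order is the one given by the expected functional equation.

The proof is by contradiction. A nonzero $H^2$ gives a linear form on the cohomology of a curve $C$, with coefficients in a unipotent sheaf. Fix a map $x:C\to\PP^1$. A reciprocity law then compares the value of a function $g$ on a fiber $x=s$ with the value of $x-s$ on the zeros of $g$. Each side is a sum of archimedean terms and of contributions from the intersection points of the two divisors on an arithmetic surface. We choose $s$ and $g$ at random, subject to all these points having small norm. The contributions are then pairwise nearly independent, and an exact relation among them must be trivial. This contradicts a lower bound for their $\ell$-adic denominators.

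Several ingredients have well-known antecedents. Zagier used the abundance of $S$-unit equations to produce polylogarithm relations \cite{Zagier}. Garland deduced cohomological vanishing from a spectral form of near independence \cite{Garland}. Classes ramified at one prime are tested against a Selmer class in Flach's work \cite{Flach}, and our Kummer theory follows Ribet \cite{Ribet}. Second moments over the coefficients of a polynomial are used by Skorobogatov and Sofos \cite{SS}.

Section~\ref{sec:form} constructs the linear form and estimates its denominators. Section~\ref{sec:reciprocity} proves the reciprocity law. Section~\ref{sec:random} contains the analytic number theory, and Section~\ref{sec:rigidity} the rigidity argument. These two sections use no cohomology. The results above are proved in Section~\ref{sec:proof}.

\section{A linear form on the cohomology of a curve}\label{sec:form}
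Suppose that Theorem~\ref{thm:main}(i) fails for $n=k+1$, where $k\geq1$. Let $\epsilon$ be the quadratic character of $\Q(\sqrt{-1})$. Soul\'e's theorem \cite{Soule} (see \cite[Chapter VI]{Weibel} for all $\ell$) and the Euler characteristic formula give, for every number field $L$ and $j\geq2$,
\begin{equation}\label{eq:soule}
 \begin{gathered}
 H^2(L,\Ql(j))=0,\qquad \dim H^1(L,\Ql(j))<\infty,\\
 H^1(L,\Ql(j)\otimes\epsilon^j)=0\quad\text{if $L$ is totally real.}
 \end{gathered}
\end{equation}
For a closed point $Q$ of a smooth curve $U$, let $i_{Q*}$ be the Gysin map and let $\bd_Q:H^1(Q,\mathcal F)\to H^2_c(U\setminus Q,\mathcal F)$ be the boundary map. If $f$ is a unit on $U\setminus Q$ with Kummer class $(f)$, then
\begin{equation}\label{eq:boundary}
 \bd_Q(\beta)\cup(f)=\pm\ord_Q(f)\,i_{Q*}\beta\quad\text{in }H^3_c(U,\mathcal F(1)),
\end{equation}
with a universal sign.

\subsection{The curve and two points}
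\begin{lemma}\label{lem:curve}
There are a smooth projective geometrically connected curve $C/\Q$, a point $P_0\in C(\Q)$, a morphism $x:C\to\PP^1$ with $x(P_0)\neq\infty$, and an open interval $\mathcal I\subset\mathbb R$ with the following properties. The degree $d$ of $x$ is at least $7$, its geometric monodromy group is $S_d$, and each fiber over $\mathcal I$ consists of $d$ distinct real points. Moreover, $V=V_\ell\Jac(C)$ satisfies
$H^2(\Q,V(k+1)\otimes\epsilon^{k+1})\neq0$.
\end{lemma}
\begin{proof}
By Weil restriction and Shapiro's lemma, we may assume that $K=\Q$. Take for $C$ a smooth complete intersection through the origin $P_0$ of the twist of $A$ by $\epsilon^{k+1}$. That twist is an isogeny factor of $\Jac(C)$, which gives the last assertion.

At a general real point near $(P_0,\ldots,P_0)$, the Abel map on $C^{\operatorname{genus}(C)}$ is a local diffeomorphism to $\Jac(C)(\mathbb R)^0$. Sufficiently long sums of a nonempty open set cover this compact torus. Hence, for suitable large $d$, the fiber of $C^d\to\Jac(C)$ over zero has a smooth real point. The fiber is irreducible, so a nearby real point has distinct coordinates. Thus $|dP_0|$ contains a sum of distinct real points. Take a general rational pencil close to one containing this divisor. Its branching is simple, so its monodromy group is $S_d$.
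\end{proof}

By \eqref{eq:soule}, the nonzero group in the lemma is $H^3(C,\Ql(k+2)\otimes\epsilon^{k+1})$. Choose a nonzero linear form on it. For a number field $E\ni\sqrt{-1}$, corestriction gives a form $\Phi$ on $H^3(C_E,\Ql(k+2))$ that is nonzero on the summand $H^2(E,V(k+1))$. Again by \eqref{eq:soule},
\begin{equation}\label{eq:parity}
 \Phi\bigl(i_{Q*}H^1(Q,\Ql(k+1))\bigr)=0
\end{equation}
whenever $Q$ lies over a closed point of $C$ with totally real residue field. This applies to $P_0$ and to all points over $\mathcal I\cap\Q$.

By Poitou--Tate duality \cite[Chapter II]{Milne}, a linear form on $H^2(G_{E,S},X(1))$ is represented by a cocycle with values in $X^*$, together with local trivializations at the finite places of $S$. The module $V(k)^*\cong V(-k-1)$ has no local invariants, by its Frobenius weights away from $\ell$ and its Hodge--Tate weights at $\ell$. Hence $\Phi$ gives a nonzero class $b_0\in H^1(E,V(k)^*)$, compatible with extension of $E$.

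Let $\Gamma$ be the kernel of the action of $G_E$ on $V$. By Bogomolov's theorem \cite{Bogomolov}, $G_E/\Gamma$ contains an open group of homotheties. By Sah's lemma, restriction to $\Gamma$ is therefore injective on $H^1$ for each of the modules $V$, $V(k)^*$ and $\Ql(1)$.

\begin{lemma}\label{lem:point}
One can choose $E$ and $P_1\in C(E)$, with $x(P_1)\in\mathcal I\cap\Q$, so that the Kummer class $a\in H^1(E,V)$ of $P_1-P_0$ satisfies $\langle b_0(\Gamma),a(\Gamma)\rangle\neq0$.
\end{lemma}
\begin{proof}
Start with $E=\Q(\sqrt{-1})$. The annihilator of $b_0(\Gamma)$ is a proper Galois submodule of $V$, unchanged by finite extension of $E$. By Faltings's theorems \cite{Faltings}, it is the kernel of a nonzero $\pi\in\operatorname{End}(\Jac(C)_E)\otimes\Ql$. Write $\pi=\sum c_j\pi_j$, with nonzero endomorphisms $\pi_j$ and $\Q$-linearly independent $c_j$. If the assertion fails for $P_1$, then $\pi a=0$, so $\pi_1(P_1-P_0)$ is torsion. There are infinitely many candidates $P_1$, all of degree at most $d$. The map $\pi_1|_C$ is finite, and there are only finitely many torsion points of bounded degree. Some candidate therefore works.
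\end{proof}

\subsection{Kummer sheaves}
A finite dimensional subspace $Z\subset\mathcal O(U)^\times\otimes\Ql$ defines a Kummer extension
$0\to\Ql(1)\to\mathcal K\to Z\to0$ on $U$.
The graded pieces of $\Sym^k\mathcal K$ are $\Sym^jZ\,(k-j)$ for $0\leq j\leq k$. By a \emph{system} $T$ in $Z$ we mean subspaces $T_j\subset\Sym^jZ$ such that $T_0=\Ql$ and
\[
 T_j\subset T_j^+:=\{f\in\Sym^jZ:\partial f\in T_{j-1}\text{ for all }\partial\in Z^*\}.
\]
Monodromy acts on polynomials by translations and scalings. A system therefore defines a subsheaf $\cL(T)\subset\Sym^k\mathcal K$, with subsheaf $\Ql(k)$ and quotient $T_k$.

We use the following extension step twice. Let $T\subset T'$ be systems that differ only in degree $j$, and let $\Phi$ be defined on $H^3_c(U,\cL(T)(2))$. Its composite with the connecting map is a pairing
\begin{equation}\label{eq:obstruction}
 (T'_j/T_j)\times H^2_c(U,\Ql(k-j+2))\longrightarrow\Ql.
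\end{equation}
After $T_j'$ is replaced by the inverse image of the left kernel, $\Phi$ extends to $H^3_c(U,\cL(T')(2))$.

Let $u_1,\ldots,u_R$ be distinct rational primes exceeding $|x(P_0)|$ and $|x(P_1)|$, and let $Z_0\subset\Q^\times\otimes\Ql$ be their span. The integer $R$ will be fixed after Lemma~\ref{lem:extension}.

\begin{lemma}\label{lem:constant}
There are a constant $c_1$ independent of $R$, a system $T^0$ in $Z_0$, and an extension of $\Phi$ to $H^3(C_E,M(2))$, where $M=\cL(T^0)$, such that:
\begin{enumerate}
\item $T^0_j$ has codimension at most $c_1$ in $(T_j^0)^+$;
\item there are linear forms $\lambda_\fp$ on $T^0_k$, indexed by the primes of $E$, with
\[
 \Phi(i_{P_1*}\kappa-i_{P_0*}\kappa)=\sum_\fp\lambda_\fp(v_\fp\kappa)\qquad(\kappa\in H^1(E,M(1))).
\]
Here $v_\fp\kappa$ is the valuation of the image of $\kappa$ in $T^0_k\otimes E^\times$.
\end{enumerate}
\end{lemma}
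\begin{proof}
Add one degree at a time, using \eqref{eq:obstruction} with $U=C_E$. The groups $H^2(C_E,\Ql(j))$ are finite dimensional for $j\geq2$. Suppose that the left side of (ii) vanishes for the module constructed before step $j$; for $j=1$ this is \eqref{eq:parity}. After step $j$, it factors through $T^0_j\otimes H^1(E,\Ql(k-j+1))$, onto which $H^1$ surjects by \eqref{eq:soule}. For $j<k$, shrink $T^0_j$ to the left kernel of this pairing. For $j=k$, shrink it to the annihilator of $\mathcal O_E^\times$. The number of conditions does not depend on $R$.
\end{proof}

\begin{lemma}\label{lem:extension}
Let $\sigma_0,\ldots,\sigma_R\in\mathcal I\cap\Q$ be distinct, and let $U\subset C_E$ be the complement of their fibers. Let $Z\supset Z_0$ be spanned by finitely many units on $\PP^1_\Q\setminus\{\sigma_i\}$. There is a system $T\supset T^0$ in $Z$, with $T_k\cap\Sym^kZ_0=T^0_k$, such that $\Phi$ extends to $H^3_c(U,\cL(T)(2))$. The codimension of $T_j$ in $T_j^+$ is at most $c_2$ for $j=1$ and at most $c_2R$ for $j\geq2$, where $c_2$ is independent of $R$, $Z$ and the $\sigma_i$.
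\end{lemma}
\begin{proof}
Restrict $\Phi$ to $H^3_c(U,M(2))$, and enlarge $T^0$ in degrees $1,\ldots,k$ successively by \eqref{eq:obstruction}. The boundary sequence and \eqref{eq:soule} give $\dim H^2_c(U,\Ql(j))=O(R)$ for $j\geq2$. In degree one, the pairing is $(z,\beta)\mapsto\pm\Phi(\beta\cup(z))$. By \eqref{eq:boundary} and \eqref{eq:parity} it vanishes on boundary classes, so its rank is at most $\dim H^2(C_E,\Ql(k+1))$. At most $c_1$ further conditions in each degree ensure that $T_j\cap\Sym^jZ_0=T_j^0$.
\end{proof}

We now fix $R$ with the first property below, and then define $D$:
\begin{equation}\label{eq:RD}
 \binom{R+k-1}{k}>c_2kR^{k-1}+1,\qquad D=k\binom{R+k-1}{k}+k+1.
\end{equation}
We also fix the $u_i$, the module $M$ and the forms $\lambda_\fp$.

\subsection{Denominators}
Let $\mathcal P(y)$ be the set of degree one primes of $E$ with $|\log(\Nm\fp/y)|\leq1$.

\begin{proposition}\label{prop:chebotarev}
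There is $\delta_0>0$ with the following property for all large $y$. Call $w\in T^0_{k,\C}$ \emph{exceptional} if $\lambda_\fp(w)$ agrees with an affine function of $\log\Nm\fp$ for all but a proportion $\delta_0$ of $\mathcal P(y)$. Then the exceptional vectors span a space of dimension at most one.
\end{proposition}
\begin{proof}
Put $X=V\otimes M$, and let $b$ be a cocycle in $X^*$ representing $\Phi$ on $H^2(G_{E,S},X(1))$. It lifts $b_0$. Choose stable lattices, and rescale so that $a$, $b$ and the local trivializations are integral. Let $\fp\notin S$ have Frobenius element $F$. If an integral class $\beta\in H^2(G_{E,S\cup\fp},X(1))$ has residue represented by a vector $r$ of the lattice, then
\begin{equation}\label{eq:fractional}
 \Phi(\beta)\equiv\pm\langle(F-1)^{-1}b(F),r\rangle\pmod{\mathbb Z_\ell}.
\end{equation}
Indeed, after $\fp$ is added to $S$, the form $\Phi$ is represented by the same data together with the trivialization $(F-1)^{-1}b(F)$ at $\fp$. Only this last datum can fail to be integral.

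Choose $h\in G_E$ acting on $V$ by a scalar of infinite order, with $h^{\ell^j}\to1$ in all the representations under consideration, including those defined by $a$ and $b$. For $\gamma\in\Gamma$ and large $j$, put $\tau=\gamma h^{\ell^j}$. It acts on $V$ by a scalar $t\neq1$ close to $1$, and on $\Ql(1)$ by $t^2$. Each $w\in T^0_k$ has a unique $\tau$-invariant lift $w_\tau\in M$. If $\chi_0:G_E\to Z_0^*(1)$ is the Kummer cocycle, this lift is the translate of the polynomial $w$ by $\chi_0(\tau)/(1-t^2)$. Hence $(1-t^2)^kw_\tau$ tends to the element $w(\chi_0(\gamma))$ of $\Ql(k)\subset M$ as $j\to\infty$.

Let $w$ be integral and let $F$ be sufficiently close to $\tau$. A fixed multiple of $(1-t^2)^kw_F$ is the residue of an integral class $\kappa\in H^1(G_{E,S\cup\fp},M(1))$. To see this, note that the obstruction lies in a fixed finitely generated $H^2$ of $G_{E,S}$, and that it is torsion by \eqref{eq:soule} and the finiteness of the class group. Apply \eqref{eq:fractional} to $a\cup\kappa=\pm(i_{P_1*}\kappa-i_{P_0*}\kappa)$. The primes of $S$ contribute a bounded amount in Lemma~\ref{lem:constant}(ii), so
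\[
 \lambda_\fp(w)=\pm\langle(F-1)^{-1}b(F),a(F)\otimes w_F\rangle+O(|1-t|_\ell^{-k}).
\]
At $F=\tau$ the pairing equals $(t^{-1}-1)^{-1}\langle b(\tau),a(\tau)\otimes w_\tau\rangle$. Thus, for $j$ large and $F$ close to $\tau$, the form $\pm2^k(1-t)^{k+1}\lambda_\fp$ is as close as we wish to
\[
 \lambda_\gamma:w\longmapsto\langle b_0(\gamma),a(\gamma)\rangle\,w(\chi_0(\gamma)).
\]

The homothety acts by distinct scalars on the targets of $b_0$, $a$ and $\chi_0$. The joint image of $\Gamma$ is therefore Zariski dense in the product of their three spans, and the last span is $Z_0^*$. By Lemma~\ref{lem:point}, no nonzero $w$ is killed by all the $\lambda_\gamma$. Choose $\gamma_1,\ldots,\gamma_\nu$ giving a basis of $(T^0_k)^*$, and put $\gamma_0=1$. Chebotarev's theorem gives sets of primes $\mathcal C_0,\ldots,\mathcal C_\nu$ of positive density such that the forms $\lambda_{\fp_i}-\lambda_{\fp_0}$, $1\leq i\leq\nu$, are a basis for every choice of $\fp_i\in\mathcal C_i$.

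Take $3\delta_0$ below all these densities. Two independent exceptional vectors would have a nonzero combination $w$ with $\lambda_\fp(w)$ constant outside a proportion $2\delta_0$ of $\mathcal P(y)$. The remaining primes meet every $\mathcal C_i$, which is impossible.
\end{proof}

\section{Reciprocity and mixed Tate motives}\label{sec:reciprocity}
We recall what we need from Deligne and Goncharov \cite{DG}. Mixed Tate motives over a number field $L$ are, through the graded fiber functor $\omega$, the graded representations of a free graded Lie algebra $\mathfrak u$ \cite[Propositions 2.2 and 2.3, and 2.5]{DG}. Its part $\mathfrak u_1$ is dual to $L^\times\otimes\Q$, and its generators of degree $j\geq2$ are dual to $K_{2j-1}(L)_\Q$. The unipotent fundamental groupoid of $\PP^1_L$ minus finitely many rational points, with rational or tangential base points, is a pro-object of this category \cite[Section 4]{DG}. Its realizations are the usual $\ell$-adic and Hodge ones. We extend coefficients to $\C$.

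Let $L\supset E$, and let $\iota:L\to\C$ run over the embeddings that fix $\sqrt{-1}$. The logarithm of the unipotent automorphism of $\omega$ that compares the period matrix at $\iota$ with its complex conjugate has homogeneous components $\partial_{j,\iota}\in\mathfrak u_{j,\C}$. On $K_{2j-1}(L)$, the element $\partial_{j,\iota}$ is a nonzero multiple of the Beilinson regulator at $\iota$. By Borel's theorem \cite{Borel,Burgos}, the $\partial_{j,\iota}$ with $j\geq2$, together with $\mathfrak u_1$, generate $\mathfrak u_\C$ freely. These generators are compatible with extension of $L$. Their matrix coefficients on a variation of mixed Tate structure are real analytic functions.

Take the situation of Lemma~\ref{lem:extension}, and regard $\cL=\cL(T)$ also as a sheaf on $\PP^1\setminus\{\sigma_i\}$. Its fiber $\cL_\alpha$ at an $L$-point is the realization of a motive with $\omega(\cL_\alpha)=\bigoplus T_j$. For $u\in L^\times\otimes\C$ and $w\in T_{k,\C}$, freeness gives an extension of $\Q(0)$ by $\cL_\alpha(1)$ whose cocycle is $\partial\mapsto\partial(u)w$ on $\mathfrak u_1$ and is zero on the generators $\partial_{j,\iota}$, $j\geq2$. Let $\kappa_\alpha(u,w)$ be its $\ell$-adic class. Extend $\Phi$ to $U_L$ by $[L:E]^{-1}$ times corestriction, and put
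\[
 \Phi_Q(u,w)=\Phi\bigl(i_{Q*}\kappa_{x(Q)}(u,w)\bigr)\qquad(Q\in U(L)).
\]
This is bilinear and independent of $L$.

If $u\in E^\times\otimes\C$ and $w\in T^0_{k,\C}$, all the $\kappa_\alpha(u,w)$ come from one class in $H^1(E,M(1))_\C$. Since a principal divisor has trivial cycle class, for $g\in E(C)^\times$ with divisor in $U$ we then have
\begin{equation}\label{eq:constant}
 \sum_Q\ord_Q(g)\Phi_Q(u,w)=0,\qquad
 \Phi_{P_1}(u,w)-\Phi_{P_0}(u,w)=\sum_\fp v_\fp(u)\lambda_\fp(w).
\end{equation}
Here and below, $Q$ runs over geometric points, and we assume $P_0,P_1\in U$.

For an integer pair $s=(s_1,s_2)$, we also write $s$ for $s_1/s_2$, and $X_s$ for the fiber $x^{-1}(s)\subset C_E$. Let $z_i$ be an integral binary linear form vanishing at $\sigma_i$. Call $w\in T_{k,\C}$ \emph{invariant at $s$} if it is a polynomial in elements $z\in Z$ with $z(s)=0$ in $\Q^\times\otimes\Ql$. Such a $w$ lifts uniquely to a Galois invariant of $\cL_{s,\C}$.

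\begin{proposition}\label{prop:reciprocity}
Let $g\in E(C)^\times$. Suppose that $\infty$, the $\sigma_i$, and the images $x(Q)$ of the zeros and poles of $g$ are distinct. There are linear forms $\Psi_i$ and $\Psi_\theta$, independent of $s$ and $w$, such that
\begin{equation}\label{eq:reciprocity}
 \begin{split}
 \Phi\bigl(i_{X_s*}(w\cup(g))\bigr)={}&\pm\sum_Q\ord_Q(g)\,\Phi_Q\bigl(s_1-s_2x(Q),w\bigr)\\
 &+\sum_{i=0}^R\Psi_i\bigl(z_i(s_1,s_2)\otimes w\bigr)+\sum_\theta\theta\cdot\Psi_\theta(w)
 \end{split}
\end{equation}
whenever $s$ avoids these points and the branch points of $x$, and $w$ is invariant at $s$. Here $\theta$ runs over a finite list, including $1$, of real analytic functions of $s$, the $\sigma_i$, and the complex images of the $x(Q)$. The list depends only on $k$, $R$, $[E:\Q]$ and the number of points $Q$.
\end{proposition}
\begin{proof}
Let $Y\subset\PP^1_L$ be the complement of the $\sigma_i$ and the $x(Q)$, with $L$ large. Define $\Psi(\beta)=\Phi(x^*\beta\cup(g))$ for $\beta\in H^2_c(Y,\cL(1))$. The left side of \eqref{eq:reciprocity} is $\Psi(i_{s*}w)$, and \eqref{eq:boundary} gives
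\begin{equation}\label{eq:psiboundary}
 \Psi\bigl(\bd\kappa_{x(Q)}(u,w)\bigr)=\pm\ord_Q(g)\Phi_Q(u,w).
\end{equation}

We find linear relations among these classes. Let $\Pi$ be the completed group algebra of $Y$ at the base point $\infty$. Under $\omega$, it is generated by degree one elements $e_\alpha$, one for each puncture, with $\sum e_\alpha=0$. For a finite set $\Sigma\ni\infty$ of rational points, let $\mathfrak i_\Sigma$ be the kernel of the augmentation on the direct sum of the path modules from $\infty$ to the points of $\Sigma$. The middle term of the localization sequence
\[
 0\to H^1_c(\overline Y,\cL(1))\to H_1(\overline Y,\Sigma;\cL)\to\bigoplus_{s\in\Sigma}\cL_s
\]
is $\mathfrak i_\Sigma\otimes_\Pi\cL_\infty$. So the sequence is the realization of a sequence of mixed Tate motives.

Let $\gamma_s$ be the path of degree zero from $\infty$ to $s$, and write $\partial\gamma_s=\gamma_s\Xi_s(\partial)$ for $\partial\in\mathfrak u$. Invariance of $w$ at $s$ means that $\Xi_s(\partial)w+\partial w=0$ in $\omega(\cL_\infty)$. Hence
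\[
 \partial\bigl((\gamma_s-1)\otimes w\bigr)=\Xi_s(\partial)\otimes w.
\]
Attach to $i_{s*}w$ the data consisting of $w$ and the values of this cocycle on the generators of $\mathfrak u$. Attach to $\bd\kappa_\alpha(u,w)$ the data consisting of $0$ and the values of its cocycle. These are $\pm\partial(u)e_\alpha\otimes w$ on $\mathfrak u_1$, and zero on the other generators.

Suppose that the data of a linear combination of such classes vanish. Its image in $H^2_c(\overline Y,\cL(1))$ is then zero. The combination is therefore the extension class in $H^1(L,H^1_c(\overline Y,\cL(1)))$ obtained from the sequence above and the boundary classes. This is the realization of a motivic extension with zero cocycle, so it vanishes. It follows that $\Psi$ is a linear function of the data.

Finally, Kummer theory gives $\Xi_s(\partial)=\pm\sum_\alpha\partial(s_1-s_2\alpha)e_\alpha$ for $\partial\in\mathfrak u_1$. By \eqref{eq:psiboundary}, the punctures $x(Q)$ give the first sum in \eqref{eq:reciprocity}. The punctures $\sigma_i$ give the second, up to a term with $\theta=1$. The other functions $\theta$ are the coefficients of $\Xi_s(\partial_{j,\iota})$ for $2\leq j\leq k+1$.
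\end{proof}

\section{Random functions with smooth values}\label{sec:random}
Let $N\to\infty$, and put $y=N^{1/(100D)}$ and $\Lambda=\log N$. An event holds \emph{with high probability} if its probability tends to $1$.

\subsection{The probability space}
Fix $e\geq2d+2\operatorname{genus}(C)+3$, and a smooth model of $(C,x,P_0,P_1)$ over $\mathcal O_E[1/W_0]$. For $j=0,1$, fix a lattice in $H^0(C_E,\mathcal O(eP_j))$ that contains $1$ and becomes the module of sections of the model after inverting $W_0$. Let $W$ be a large factorial divisible by $W_0$. Let $m$ be a large fixed integer, and define $N_*$ and $N_0$ by
\[
 (N_*^dN^e)^{[E:\Q]}=N_0N=y^m.
\]
For $t\in\{1,\ldots,D\}$, consider the following independent variables.
\begin{enumerate}
\item The pair $s$ is uniform among the primitive pairs congruent to $((u_1\cdots u_R)^t,1)$ modulo $W$ for which $s_\infty=s/N$ lies in a fixed box.
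\item The function $g$ lies in one of the two lattices, each with probability $1/2$. It is congruent to $1$ modulo $W$, and is weighted by a fixed smooth bump function of $g_\infty=g/N_*$.
\item For $0\leq i\leq R$, the integral linear form $z_i$ is weighted by a fixed smooth bump function of $z_{i,\infty}=z_i/N_0$. Modulo $W$, it is the first coordinate at the prime $u_i$ and the second coordinate at all other primes. We put $u_0=1$.
\end{enumerate}
Only the law of $s$ depends on $t$. The supports are small boxes around general points, chosen so that the zeros $\sigma_i$ of the $z_i$ lie in $\mathcal I\setminus\{x(P_0),x(P_1)\}$, the zeros of $g$ are simple, and the distinctness conditions of Proposition~\ref{prop:reciprocity} hold.

A \emph{mark on $C$} is a point $\bp\in C(\mathbb F_\fp)$, with $\fp\in\mathcal P(y)$, that differs from $P_0,P_1$ and at which $x$ is \'etale. Write $p=\Nm\fp$. The \emph{size} of the mark is $\xi=\log(p/y)\in[-1,1]$. A rational prime $q$ with $\xi=\log(q/y)\in[-1,1]$ is also called a mark. Define measures
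\[
 \mu(\bp)=\frac{\log p}{2p^2},\qquad \mu'(q)=\frac{\log q}{2q}.
\]
Let $\mu_s$ and $\mu_g$ be the restrictions of $p\mu$ to the marks on $X_s$ and to the zeros of $g$. The prime ideal theorem, Weil's bound and a variance computation show that all four measures have mass $1+o(1)$, with high probability in the last two cases.

Let $E_s$ be the algebra of $X_s$. Call $s$ \emph{generic} if $E_s/E$ is a field extension whose Galois closure has group $S_d$. Let $\mathfrak d$ be the prime-to-$W$ ideal of $E_s$ cut out by the polar divisor $eP_j$. We consider generic $s$ and factorizations
\begin{equation}\label{eq:factor}
 (g|_{X_s})\,\mathfrak d=\bp_1\cdots\bp_m,\qquad |z_i(s_1,s_2)|=u_i^t\,q_{i,1}\cdots q_{i,m}\quad(0\leq i\leq R)
\end{equation}
into marks over distinct rational primes. The marks form $R+2$ \emph{rows} of length $m$. Write $\bq=(q_{i,j})$, and write $\bm_J$ for the marks in a set $J$ of positions. Taking norms in \eqref{eq:factor} gives
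\begin{equation}\label{eq:slices}
 \sum_j\xi(\bp_j)=F_*(s_\infty,g_\infty),\qquad \sum_j\xi(q_{i,j})=F_i:=\log|z_{i,\infty}(s_\infty)|-t\log u_i.
\end{equation}
These real analytic functions do not depend on $N$, $W$ or $m$. Each equation cuts out a slice of the cube $[-1,1]^m$. Its volume, for the measure $\delta(\sum\xi-F)\prod d\xi/2$, is a smooth function on the boxes, since we may assume that the $F$'s avoid integer values.

Give each row the weight
\[
 \varkappa_s\cdot(\text{volume of its slice})^{-1}\prod_{\text{marks in the row}}\tfrac12\log p,
\]
where $p$ is the norm of the mark. The constant $0<\varkappa_s\leq\Lambda^{O(1)}$, which also depends on the row and the lattice, is specified in the proof of Lemma~\ref{lem:twopoint}. For fixed $z=(z_i)$, multiply the law of $(s,g)$ by these weights and normalize. Let $\E$ be the resulting expectation on the factorizations \eqref{eq:factor}.

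We call $s_\infty$, $g_\infty$ and the sizes the \emph{coarse variables}. Let $\Theta$ be a continuous function of them, and specify some positions in a row. Multiply $\Theta$ by the uniform probability measure on the slice, and project to the specified sizes. We say that the resulting density $\overline\Theta$, with respect to $\prod d\xi/2$, is obtained by \emph{integrating out} the row. For $\Theta=1$ and at most $2D+4$ specified positions, it is bounded above and below by positive constants, since $m$ is large.

\begin{proposition}\label{prop:independence}
For $m$ sufficiently large, one can choose $W=W(N)$ and $z=z(N)$ so that the following holds for every $t$. Let $I$ be a set of at most two positions in the row of $g$. Let $J$ have at most two positions in that row and at most $2D$ in the others. Uniformly for functions $|f|,|h|\leq1$ and for $\Theta$ in a compact set of continuous functions:
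\begin{enumerate}
\item $\E[f(s,\bq,\bp_I)\,h(g,\bm_J)\,\Theta]=\E_0[fh\overline\Theta]+o(1)$, where only the row of $g$ is integrated out. Under $\E_0$, the pair $(s,\bq)$ has its law under $\E$. The $\bp_i$ with $i\in I$ are drawn independently from $\mu_s$, and the other $\bp_j$ with $j\in J$ from $\mu$. Finally, $g$ is drawn from its original law, conditioned to vanish at the $\bp_j$ with $j\in J$.
\item $\E[h(g,\bm_J)\,\Theta]=\E_1[h\overline\Theta]+o(1)$, where all rows are integrated out. Under $\E_1$, the variables $s_\infty$ and $g$ are independent with their original laws, and the marks in $J$ are drawn independently from $\mu_g$ and $\mu'$.
\end{enumerate}
\end{proposition}

In the next two lemmas, $W$ is fixed. We state them for the row of $g$. They apply equally to the row of $z_i$, with $C=\PP^1$, $E=\Q$ and $d=1$.

\subsection{Hecke characters of the fibers}
For a unitary Hecke character $\chi$ of $E_s$, put $\widehat\mu_s(\chi)=\int\chi(\bp)\,d\mu_s$, and let $\|\chi\|$ be one plus the largest absolute value of its archimedean parameters. Characters are \emph{equivalent} if their ratio is a power $\Nm^{i\tau}$ of the norm. We consider only conductors of norm at most $N^c$, for a fixed $c$.

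\begin{lemma}\label{lem:hecke}
\begin{enumerate}
\item There is $m_1$ such that $\sum_\chi|\widehat\mu_s(\chi)|^{m_1}\leq\Lambda^{O(1)}$ for generic $s$ and every set of inequivalent characters with $\|\chi\|\leq N$.
\item Given $B',B''>0$, there is a set $\mathcal E$ of at most $\Lambda^{O_{B'}(1)}$ integers, each exceeding $\Lambda^{B''}$, with the following property. Outside a set of $s$ of probability at most a fixed negative power of $N$, the point $s$ is generic, and for $\|\chi\|\leq\Lambda^{B'}$ one of these cases occurs:
\begin{itemize}
\item $\chi=\Nm^{i\tau}$ and $\widehat\mu_s(\chi)=\frac12\int_{-1}^1(y\exp\xi)^{i\tau}d\xi+O(\Lambda^{-B'})$;
\item $\chi=\chi'\circ\Nm_{E_s/E}$, and the norm of the conductor of $\chi'$ lies in $\mathcal E$;
\item $\widehat\mu_s(\chi)=O(\Lambda^{-B'})$.
\end{itemize}
\end{enumerate}
\end{lemma}
\begin{proof}
Call two pairs $(s,\chi)$ \emph{disjoint} if the induced representations $\Ind\chi$ of the Weil group $W_E$ have no common constituent, even after a norm twist. Define a completely multiplicative function $a_\chi$ on the ideals of $E$: it is the Frobenius trace of $\Ind\chi$ at unramified primes of norm exceeding $d^4$, and zero at other primes.

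For disjoint pairs, the Dirichlet series of $a_\chi\overline{a_{\chi'}}$ is a product of entire Hecke $L$-functions of the factors of $E_s\otimes_EE_{s'}$, times an Euler product of size $N^{O(1)}$ in the half-plane $\operatorname{Re}\geq3/4$. The convexity bound gives
\[
 \sum_{\mathfrak n}a_\chi(\mathfrak n)\overline{a_{\chi'}(\mathfrak n)}\exp(-\Nm\mathfrak n/X)\ll X^{3/4}N^{O(1)}.
\]
For equal pairs, the sum is at most $X(\log X)^{O(1)}$. There are $N^{O(1)}$ pairs up to equivalence. Moreover, $\widehat\mu_s(\chi)=\sum_{\fp\in\mathcal P(y)}a_\chi(\fp)\log p/(2p)+O(\Lambda/y)$. The power $m_1/2$ of this sum is a Dirichlet polynomial of length $X\asymp y^{m_1/2}$, whose coefficients have sum of squares at most $\Lambda^{O(1)}/X$. For $m_1$ large and even, the Hal\'asz--Montgomery inequality \cite[Chapter 1]{Montgomery} now gives
\begin{equation}\label{eq:largesieve}
 \sum|\widehat\mu_s(\chi)|^{m_1}\leq\Lambda^{O(1)}
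\end{equation}
over any family of pairwise disjoint pairs with $\|\chi\|\leq N$. Two characters of the same field that are not disjoint become conjugate, up to equivalence, on its Galois closure. Each is therefore disjoint from all but $O(1)$ others, which proves (i).

Call $\chi$ \emph{large} if $\|\chi\|\leq\Lambda^{B'}$ and $|\widehat\mu_s(\chi)|\geq\Lambda^{-B'}$. Suppose that $E_s$ and $E_{s'}$ have different Galois closures, and that $\pi$ is a common irreducible constituent of two induced characters. The Weil groups of the two closures have abelian normal images under $\pi$, so their product has solvable image. That product maps onto a nontrivial normal subgroup of $S_d$. It follows that the image of $\ker\pi$ in $S_d$ contains $A_d$, and so $W_{E_s}\ker\pi=W_E$. Thus $\pi$ remains irreducible on $W_{E_s}$, and $\chi$ is its restriction. In particular, $\chi$ comes from $E$ by the norm.

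By \eqref{eq:largesieve}, only $\Lambda^{O_{B'}(1)}$ Galois closures can therefore support a large character that does not come from $E$. Apply the quantitative Hilbert irreducibility theorem \cite{Cohen} to $s$ and to the pair $(s,s')$. It shows that $s$ is generic, and that the two closures differ, with a power saving in the exceptional probability. Hence any one closure occurs with probability at most a negative power of $N$, and we may discard all these $s$.

For $\chi'$ on $E$ we have $\Ind(\chi'\circ\Nm)=\chi'\oplus(\chi'\otimes\mathrm{std})$. For $d\geq7$, the standard representation of $S_d$ is projectively faithful, is fixed by all automorphisms, and has no self-twist. Inequivalent $\chi'$ thus give disjoint pairs. By \eqref{eq:largesieve}, only $\Lambda^{O_{B'}(1)}$ equivalence classes of $\chi'$ are large for some generic $s$. For a fixed $\chi'$, the difference
\[
 \widehat\mu_s(\chi'\circ\Nm)-\sum_{\fp\in\mathcal P(y)}\chi'(\fp)\frac{\log p}{2p}
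\]
has mean square $y^{-1+o(1)}$, by Weil's bound and the equidistribution of $s$ modulo two primes. Take a union bound over these classes, the trivial class, and a fine net of norm twists. The prime ideal theorem for Hecke characters, with conductor and parameters bounded by a power of $\log y$ \cite{Mitsui}, then proves (ii). Here $\mathcal E$ consists of those conductor norms of the classes just found that exceed $\Lambda^{B''}$.
\end{proof}

\subsection{Two fibers}
Consider the following laws on pairs $(s,s')$. Draw at most $2D+8$ primes from $\mu'$, then draw $s$, and then draw $s'$ subject to $s'=s$ in $\PP^1(\mathbb F_p)$ at those primes. For a constant $c$ independent of $W$, put
\[
 \mathfrak S=\prod_{p\mid\det(s,s'),\ p\nmid W}(1+c/p)\qquad(s\neq s').
\]
If $p_W$ is the least prime not dividing $W$, then $\mathfrak S$ has mean $1+O(1/p_W)+o(1)$. This remains true when the chosen primes and residues are fixed, as one sees by expanding the product over divisors.

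Fix at most $2D+4$ positions in a row, and marks in these positions lying on both $X_s$ and $X_{s'}$. Let $\Theta$ be a smooth function of $(s_\infty,g_\infty)$ times an exponential $\exp(i\sum\tau_j\xi_j)$. Let $\omega_s(g)$ be the sum, over the factorizations of that row containing the fixed marks, of $\Theta$ times the weight of the row, with the factors $\frac12\log p$ of the fixed marks omitted. Define $\omega'_{s'}$ in the same way from a second function $\Theta'$. Let $\E_g$ be expectation over $g$, conditioned to vanish at the fixed marks.

\begin{lemma}\label{lem:twopoint}
For $m$ sufficiently large and every $B$, outside a set of pairs of probability $O(\Lambda^{-B})$ under each of the above laws,
\[
 \E_g[\omega_s\overline{\Theta'}]=\E_g[\overline\Theta\,\overline{\Theta'}]+O(\Lambda^{-B}),\qquad
 \E_g[\omega_s\omega'_{s'}]=\mathfrak s\,\E_g[\overline\Theta\,\overline{\Theta'}]+O(\Lambda^{-B}),
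\]
where $|\mathfrak s-1|\leq\mathfrak S-1$. Here $\overline\Theta$ and $\overline{\Theta'}$ are evaluated at $s$ and $s'$, respectively.
\end{lemma}
\begin{proof}
We prove the second formula; the first is the same argument with one field. Let $\Delta$ be the product of $\det(s,s')$ and the values at $s,s'$ of the binary discriminant form of $x$. By the choice of $e$, sections restrict surjectively to the divisor $X_s+X_{s'}$ on the model. So the image of our lattice in $E_s\times E_{s'}$ has index dividing $(W\Delta)^{O(1)}$ in the corresponding fractional ideal.

Apply Lemma~\ref{lem:hecke} with $B'$ large in terms of $B$, and $B''$ large in terms of $B'$. Discard the pairs in which $s$ or $s'$ is excluded there, those with $|s-s'|<\Lambda^{-B}$, and those for which a member of $\mathcal E$ divides a fixed large power of $W\Delta$. The last condition forces $\Delta$ to be divisible by one of $|\mathcal E|$ given integers, each at least a fixed positive power of $\Lambda^{B''}$. Such an integer $f\leq N^{O(1)}$ divides the value of the fixed polynomial $\Delta$ with probability $O(f^{-c'}+y^{-c'})$, for some $c'>0$. Indeed, $f$ is divisible by one of the chosen primes only with probability $y^{-1+o(1)}$. Otherwise, count zeros modulo $f$ if $f\leq y$, and modulo a divisor in $[y^{1/2},y]$ or a prime factor exceeding $y^{1/2}$ if $f>y$. The discarded set therefore has probability $O(\Lambda^{-B})$.

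The kernel of restriction to the two fibers has a basis of length $N^{O(1)}$, and $N_*$ is a larger power of $N$ when $m$ is large. Apply Poisson summation in this kernel. The probability that $g$ restricts to a given $\alpha\in E_s\times E_{s'}$ is then, up to an error smaller than every power of $N$, the value at $\alpha$ of an adelic density. This density is the image of the real and profinite laws of $g$.

Convert it to a density for multiplicative Haar measure, multiply by the smooth parts of the weights, and restrict to the ideles with the valuations prescribed by $\mathfrak d$, $W$ and the fixed marks. Call the result $\Upsilon$. It is invariant under the finite units congruent to $1$ modulo $(W\Delta)^{O(1)}$. At infinity it has bounded support in logarithmic coordinates, and its derivatives of order $r$ are at most $\Lambda^{O(B(r+1))}$ relative to its mass.

We may ignore free marks that lie over a prime dividing $\Delta$, and repeated primes. These events have probability $O(\Lambda/y)$ in $g$, and $\omega\leq\Lambda^{O(1)}$. For any other choice of the free marks, represented by an idele $\mathbf x$, we must sum $\Upsilon(\alpha/\mathbf x)$ over $\alpha\in(E_s\times E_{s'})^\times$. Fourier inversion on the idele class group gives
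\begin{equation}\label{eq:fourier}
 \E_g[\omega_s\omega'_{s'}]=\varkappa_s\varkappa_{s'}\int\widehat\Upsilon(\chi,\chi')\prod_{j\text{ free}}\widehat\mu_s(\chi\Nm^{i\tau_j})\,\widehat\mu_{s'}(\chi'\Nm^{i\tau'_j})\,d\chi\,d\chi'+O(y^{-1/2}),
\end{equation}
where unimodular constants have been absorbed in $\Upsilon$.

Let $\varphi_p=\prod_{\mathfrak P\mid p}(1-1/\Nm\mathfrak P)$, over the primes of $E_s$. Let $\pi_p$ be the local probability, with no fixed marks, that $g|_{X_s}$ has the prescribed valuations above $p$. Define
\[
 \varkappa_s=\operatorname{Res}_1\zeta_{E_s}\cdot\prod_p\varphi_p/\pi_p.
\]
Only primes dividing $W$ or the discriminant contribute to the product, and $\varkappa_s\leq\Lambda^{O(1)}$. With the usual convergence factors, the norm one idele class group has volume $\operatorname{Res}_1\zeta_{E_s}$. Thus the finite places and the volumes in \eqref{eq:fourier} combine to a factor $\mathfrak s$: the product over $p$ of the joint local probability divided by $\pi_p(s)\pi_p(s')$. The factor at $p$ is $1$ if $p\mid W$ or $p\nmid\det(s,s')$, and is $1+O(1/p)$ otherwise.

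By Lemma~\ref{lem:hecke}(ii) and Mellin inversion, the pairs of norm characters contribute the stated main term. For the other characters, the normalized coefficient in \eqref{eq:fourier} is $O(\mathfrak S)$. It decays faster than any power once $\|\chi\|+\|\chi'\|$ exceeds $\Lambda^{O(B)}$. In the range $\|\chi\|,\|\chi'\|\leq\Lambda^{B'}$, the second case of Lemma~\ref{lem:hecke}(ii) has been excluded, by the conductor formula for induced representations. So one factor $\widehat\mu$ is $O(\Lambda^{-B'})$, and the remaining factors are summed by Lemma~\ref{lem:hecke}(i), provided that $m>m_1+2D+4$. Outside this range, use the decay together with Lemma~\ref{lem:hecke}(i) for parameters up to $N$, and with the trivial count of characters beyond $N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:independence}]
By uniform approximation, it suffices to treat countably many $\Theta$, each a product over the rows of functions of the kind above. We bound the errors on average over $z$, uniformly in $f$ and $h$, letting first $N$ and then $W$ tend to infinity. A diagonal argument then supplies $W(N)$ and $z(N)$. Since all weights are at most $\Lambda^{O(1)}$, the exceptional pairs of Lemma~\ref{lem:twopoint} contribute nothing.

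First use only the weights of the rows $z_i$, and draw up to four marks from $\mu_s$. Fixing these marks and the $q$'s in $J$ fixes the residues of $s$ at their primes. The mass of such a choice, integrated against $\Theta$, is its $\mu$- and $\mu'$-measure times $1+o(1)$ times the average of $\prod_i\omega_s(z_i)$ over these $s$. Apply Lemma~\ref{lem:twopoint} to each of the independent forms $z_i$. This average then differs from the average of $\overline\Theta$ by $o(1)$ in mean square over $z$ and the marks. Consequently:
\begin{equation}\label{eq:firstlevel}
 \parbox{0.8\textwidth}{these marks, integrated against $\Theta$, have the product law weighted by the average of $\overline\Theta$, up to $o(1)$ in total variation.}
\end{equation}

Now include the row of $g$, and fix all marks in $I\cup J$. The left side of (i) becomes an average of $h\cdot\E_s[\tilde f(s)\omega_s(g)]$, where $|\tilde f|$ is bounded by a constant times the product of the weights $\omega_s(z_i)$ for $\Theta=1$. Replace $\omega_s(g)$ by $\overline\Theta$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:twopoint}, the square of the error has mean over $z$ at most a constant times the mean of $\mathfrak S^{R+1}(\mathfrak S-1)$, plus $o(1)$. This tends to zero. We obtain (i), except that all the $\bp_j$ in $I\cup J$ are drawn from $\mu_s$, and $g$ is conditioned to vanish at all of them.

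To remove the conditions at the positions $I\setminus J$, average $f$ over $s$ with the marks fixed. By \eqref{eq:firstlevel}, the result is a bounded function of the marks, up to $o(1)$ in $L^1$. For such a function, integration against $\mu_g$ and against $\mu$ differ by $o(1)$ in mean square over $g$, because the conditions of vanishing at distinct marks are independent.

Next average $h$ over $g$, and subtract its $\mu$-mean over the $\bp_j$ with $j\in J\setminus I$. Apply the Cauchy--Schwarz inequality in $(s,\bq,\bp_I)$, which duplicates these $\bp_j$. By \eqref{eq:firstlevel}, the contribution is $o(1)$. These marks may therefore be drawn from $\mu$, and (i) follows. Part (ii) follows from (i) with $I=\varnothing$ and from \eqref{eq:firstlevel}.
\end{proof}

\section{Rigidity of linear relations}\label{sec:rigidity}
Nothing is known about the magnitudes of the terms in \eqref{eq:reciprocity}, whereas Proposition~\ref{prop:independence} concerns bounded functions. The following lemma bridges the two.

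\subsection{Local scales}
Consider a fixed finite ordered set with meets $I\wedge J$. For each $N$, let $(\mathcal F_I)$ be an increasing family of $\sigma$-algebras on a finite probability space. Assume that there is a constant $c$ such that, for $[0,1]$-valued functions $f_I$ and $f_J$ measurable for $\mathcal F_I$ and $\mathcal F_J$,
\begin{equation}\label{eq:domination}
 \E(f_J\mid\mathcal F_{I\wedge J})\leq\delta\quad\Longrightarrow\quad \E[f_If_J]\leq c\delta\,\E f_I+o(1).
\end{equation}

\begin{lemma}\label{lem:scales}
Let $X_I$ be $\mathcal F_I$-measurable vectors such that $\sum X_I\cdot\theta_I=0$ with high probability, where the $\theta_I$ are uniformly bounded random vectors. For every $\delta>0$, there are $\mathcal F_I$-measurable nonnegative multiples $Y_I$ of $X_I$, with $|Y_I|\leq1$, such that:
\begin{enumerate}
\item $\E\bigl|\sum Y_I\cdot\theta_I\bigr|\leq\delta\sum\E|Y_I|+o(1)$;
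\item if $\E|Y_I|\to0$ for all $I$, then all $X_I$ vanish with high probability.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose small $\delta_J>0$ with $c\sum_{K<J}\delta_K\leq\delta_J/2$. Define $\rho_I$ by descending induction as the maximum of $|X_I|$ and of conditional quantiles $\rho_{J|I}$, for $J>I$. These are $\mathcal F_I$-measurable and satisfy
\[
 \Pr(\rho_J>\rho_{J|I}\mid\mathcal F_I)\leq\delta_J\leq\Pr(\rho_J\geq\rho_{J|I}\mid\mathcal F_I).
\]
Put $\rho^I=\max_{K\leq I}\rho_K$, $\rho=\max_I\rho_I$ and $Y_I=X_I/\rho^I$, with $0/0=0$. If $J\not\leq I$, then $\rho^I\geq\rho_{J|I\wedge J}$. Hence \eqref{eq:domination} gives
\begin{equation}\label{eq:rare}
 \E\bigl[f_I\,\mathbf 1(\rho_J>\rho^I)\bigr]\leq c\delta_J\E f_I+o(1).
\end{equation}
Dividing the relation by $\rho$ shows that $|\sum Y_I\cdot\theta_I|\ll\sum|Y_I|\mathbf 1(\rho>\rho^I)$ wherever the relation holds. With \eqref{eq:rare}, this proves (i).

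For (ii), we show by descending induction that $\rho_I/\rho^I\to0$ in probability. Otherwise, along a subsequence, there are $J>I$, $\varepsilon\in(0,1)$ and an $\mathcal F_I$-event $\mathcal B$ of probability at least $\varepsilon$ on which $\rho_{J|I}>\varepsilon\rho^I$. On a proportion at least $\delta_J$ of $\mathcal B$ we have $\rho_J\geq\rho_{J|I}$. By \eqref{eq:rare}, we have $\rho_K\leq\rho^I$ for all $K<J$ outside a proportion $\delta_J/2+o(1)$ of $\mathcal B$. Thus $\rho_J/\rho^J\geq\varepsilon$ with probability bounded below, contrary to the induction hypothesis. Finally, wherever $\rho>0$, one of the ratios $\rho_I/\rho^I$ equals $1$.
\end{proof}

\subsection{The sizes of the marks}
The relations \eqref{eq:slices} make the sizes dependent. A signed weight removes all but the linear part of this dependence.

\begin{lemma}\label{lem:sizes}
Let $J$ be a set of at most $D+1$ positions. There are disjoint sets of positions $B_j$, for $j\in J$, with $B_j$ in the row of $j$ and disjoint from $J$, and a continuous function $\Theta_J$ with the following properties. It is a product over the rows of functions of the sizes in that row. If the positions in $J$ are specified, each factor integrates out to $1$. If the positions in $J\cup J'$ are specified, where $j\in J\setminus J'$ and $|J'\cap B_j|\leq1$, then the factor containing $j$ integrates out to an affine function of $\xi_j$.
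\end{lemma}
\begin{proof}
We first construct, for $|v|\leq2$, a smooth signed density of mass one on the slice $\sum\zeta_i=v$ of $(-1,1)^{10}$, whose one-dimensional marginals are affine in $v$. Take a symmetric bump near the origin of $\sum\zeta_i=0$, with marginal $\nu$, and translate it by $v'=v/10$ in every coordinate. Taylor's formula reads
\[
 \nu(\zeta-v')=\nu(\zeta)-v'\nu'(\zeta)+\int_0^{v'}(v'-r)\nu''(\zeta-r)\,dr.
\]
For distinct $i,i',i''$, apply $(\partial_i-\partial_{i'})(\partial_i-\partial_{i''})$ to a translate of the bump on the slice whose $i$th marginal is $\nu(\zeta-r)$. The result has $i$th marginal $\nu''(\zeta-r)$, and all its other marginals vanish. Subtracting integrals of these densities removes the ten Taylor remainders.

Now choose sets $B_j$ of ten positions. In each row, draw the $\xi_j$, $j\in J$, uniformly. Independently, draw the totals $v_j$ of the sets $B_j\cup\{j\}$ and the remaining sizes from a smooth density near zero with sum $F$. This is possible because $m$ is large. On $B_j$, use the signed density above with $v=v_j-\xi_j$. The resulting density on the slice has the required properties.
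\end{proof}

\subsection{The relation}
Call a set $J$ of positions \emph{admissible} if it has at most one position in the row of $g$ and at most $D$ in the others. Call it \emph{pointed} if it meets the row of $g$. Its \emph{type} is the number of its positions in each row.

Let $\eta$ be the vector formed by $F_*$, the indicator functions of the two lattices, and the functions $\log|g_\infty(P)|$, where $P$ runs over the complex points of $X_s$. For pointed $J$, let $\theta_J$ be the vector of monomials in $F_0,\ldots,F_R$ of degree at most $D+1-|J|$. These are linearly independent functions of $s_\infty$, since logarithms of nonproportional linear forms are algebraically independent. For other $J$, allow also $F_*$ in the monomials, and multiply them by the following functions: the real and imaginary parts of the $\theta$ in \eqref{eq:reciprocity}, and $\log|(s_1-s_2x(Q))/N|$ for the complex zeros $Q$ of $g$.

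All these functions are real analytic. We choose the boxes so that the span of $\theta_J$ in functions of $s_\infty$, and the span of $\eta$ in functions of $g_\infty$, have locally constant dimension. We replace both vectors by continuous orthonormal bases of these spans.

For $J$ not pointed, let $\Pi$ be the orthogonal projection of $L^2(s_\infty,g_\infty)$ onto the functions $\phi(s_\infty)\cdot\eta$. The operator $\mathcal T\psi=\int\theta_J\,\Pi(\psi\cdot\theta_J)\,ds_\infty$, on vector functions of $g_\infty$, is self-adjoint and has a continuous kernel. Hence $\mathcal N_J=\ker(1-\mathcal T)$ is a finite dimensional space of continuous functions. It consists of the $\psi$ for which $\psi\cdot\theta_J$ has the form $\phi(s_\infty)\cdot\eta$. Its dimension is upper semicontinuous in $z_\infty$, and we shrink the box of $z_\infty$ to make it constant. For $\varsigma\perp\mathcal N_J$, put $\mathcal R\varsigma=(1-\Pi)\bigl((1-\mathcal T)^{-1}\varsigma\cdot\theta_J\bigr)$. Then
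\begin{equation}\label{eq:fredholm}
 \int(\mathcal R\varsigma)\,\theta_J\,ds_\infty=\varsigma,\qquad \int(\mathcal R\varsigma)\,\eta\,dg_\infty=0.
\end{equation}
Moreover, $\mathcal R\varsigma-\varsigma\cdot\theta_J$ is the integral of $\varsigma$ against a continuous kernel. The same formula defines $\mathcal R\varsigma$ for a bounded function $\varsigma\perp\mathcal N_J$ of the discrete variable $g$, and \eqref{eq:fredholm} then holds up to $o(1)$, uniformly.

We fix the boxes in this way, and then choose $m$, $W$ and $z$ by Proposition~\ref{prop:independence}.

\begin{proposition}\label{prop:rigidity}
Fix $t$. Suppose that, with high probability,
\begin{equation}\label{eq:relation}
 \sum_{i=1}^m\phi(s,\bp_i)+\phi_0(s)\cdot\eta=\sum_{J\text{ admissible}}\psi_J(g,\bm_J)\cdot\theta_J.
\end{equation}
Here the functions are complex valued and depend arbitrarily on $N$. Each $\psi_J$ depends only on the type of $J$ and is symmetric in each row. For an arbitrary array $\bq$ of marks, let $\Psi(g,\bp_1,\bq)$ be the sum of the terms on the right that involve the position of $\bp_1$, with each $F_i$ replaced by $\sum_j\xi(q_{i,j})$. Then there are functions $\alpha,\beta,\beta'$ such that
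\[
 \Psi(g,\bp,\bq)=\alpha(\bp,\bq)+\beta(g,\bq)+\beta'(g,\bq)\,\xi(\bp)
\]
with high probability, when $g$ has its original law, $\bp$ is drawn from $\mu_g$, and all entries of $\bq$ are drawn independently from $\mu'$.
\end{proposition}
\begin{proof}
We may assume that all functions are real.

\emph{Normalization.} The following changes can be compensated in other terms of \eqref{eq:relation}.
\begin{enumerate}[label=(\alph*)]
\item Subtract from $\psi_J$ the symmetrization of a function that depends on one mark only through an affine function of its size. By \eqref{eq:slices}, the sum over all $J$ of the given type is a sum of terms of smaller type.
\item Subtract from $\psi_J$ a symmetric function of $\bm_J$ alone if $J$ is pointed, or a symmetric function of $\bm_J$ with values in $\mathcal N_J$ otherwise. This is compensated in $\phi$ or in $\phi_0$, respectively.
\item Subtract from $\phi(s,\bp)$ an affine function of $\xi(\bp)$ with coefficients depending on $s$. This is compensated in $\phi_0$.
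\end{enumerate}
Each change alters $\Psi$ only by a function of the form in the conclusion. It therefore suffices to show that the $\psi_J$ vanish with high probability after such changes.

Taking the types by decreasing cardinality, use (a) and (b) to minimize $\E_1|\psi_J|$. By convexity, requiring symmetry does not change the minimum. Then use (c) to minimize $\int|\phi|\,d\mu_s$. By the Hahn--Banach theorem, there are vectors $\varsigma_J(g,\bm_J)$ with
\[
 |\varsigma_J|\leq1,\qquad \varsigma_J\cdot\psi_J=|\psi_J|,
\]
that are orthogonal to all the functions in (a) and (b), symmetric or not. Likewise, there is $\varsigma(s,\bp)$ for $\phi$, orthogonal to $1$ and $\xi$ under $\mu_s$.

\emph{Rescaling.} Consider the $\sigma$-algebras generated by $(s,\bq)$, by $(s,\bq,\bp_i)$, by $(g,\bm_J)$, and by $\bm_J$, for admissible $J$. The meet of two is generated by the variables they share. They satisfy \eqref{eq:domination}, by Proposition~\ref{prop:independence} with $\Theta=1$: any two are conditionally independent over their meet under $\E_0$ or $\E_1$, and $\overline\Theta$ is bounded above and below.

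Lemma~\ref{lem:scales} gives bounded rescalings $Y_J$, $Y_i$ and $Y_0$ of $\psi_J$, $\phi(s,\bp_i)$ and $\phi_0$. Since they are nonnegative multiples, we still have $\varsigma_J\cdot Y_J=|Y_J|$ and $\varsigma Y_i=|Y_i|$. Put
\[
 \mathcal Y=\sum_JY_J\cdot\theta_J-\sum_iY_i-Y_0\cdot\eta.
\]
Order the terms as follows: pointed $J$ by decreasing cardinality, then the $Y_i$, then the other $J$ by decreasing cardinality, and finally $Y_0$. We claim that each term $Y$ satisfies
\begin{equation}\label{eq:triangular}
 \E|Y|\ll\E|\mathcal Y|+\sum_{Y'\text{ earlier}}\E|Y'|+o(1),
\end{equation}
with constants independent of $\delta$. To prove it, we multiply $\mathcal Y$ by a bounded test function and apply Proposition~\ref{prop:independence} to each product.

We use one combinatorial fact. If $J'\neq J$ and $|J'|\leq|J|$, then $|J'\setminus J|\leq|J\setminus J'|$, so some $j\in J\setminus J'$ has $|J'\cap B_j|\leq1$. By Lemma~\ref{lem:sizes} and orthogonality to (a), integration over the mark in position $j$ then annihilates $\varsigma_J\Theta_J$ against any function of $(g,\bm_{J'},s_\infty)$. The same holds for all $|J'|$ if $J$ is pointed and $J'$ is not.

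\emph{Pointed $J$.} Suppose that $J$ contains the position of $\bp_1$, and test with $(\varsigma_J\cdot\theta_J)\Theta_J$. The term $Y_J$ gives $\E_1|Y_J|$, and the later terms $Y_{J'}$ give $o(1)$ by the preceding paragraph. For $Y_0$ and for $Y_i$ with $i\neq1$, the pair $(g,\bp_1)$ is independent of the other variables under $\E_0$, and $\overline{\Theta_J}$ is affine in $\xi(\bp_1)$. These terms therefore give $o(1)$. For $Y_1$, the row of $g$ integrates out to $1$, so only $\varsigma_J$ depends on $g$. Its average over $g$ vanishes by orthogonality to (b).

\emph{The terms $Y_i$.} Test with $\varsigma(s,\bp_i)\Theta_{\{i\}}$. The term $Y_i$ gives $\E_0|Y_i|$. For each later term, $\overline{\Theta_{\{i\}}}$ is affine in $\xi(\bp_i)$, and integration against $\mu_s$ gives zero.

\emph{The other $J$.} Test with $(\mathcal R\varsigma_J)\Theta_J$, where $\mathcal R$ acts on the variable $g$. It preserves orthogonality to (a), so the later $Y_{J'}$ give $o(1)$. By \eqref{eq:fredholm}, the term $Y_J$ gives $\E_1|Y_J|+o(1)$ and the term $Y_0$ gives $o(1)$. Proposition~\ref{prop:independence} applies here because the continuous kernel of $\mathcal R$ is a uniform limit of finite sums of products.

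Finally, test $Y_0$ with $Y_0\cdot\eta/|Y_0|$. This proves \eqref{eq:triangular}. Together with Lemma~\ref{lem:scales}(i), it gives $\sum\E|Y|\ll\delta\sum\E|Y|+o(1)$. For small $\delta$, we conclude that $\sum\E|Y|\to0$. By Lemma~\ref{lem:scales}(ii), every $\psi_J$ vanishes with high probability under $\E$. By Proposition~\ref{prop:independence}(ii), the same holds under $\E_1$.
\end{proof}

\section{The vanishing theorem and Selmer groups}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
We continue with the data of Section~\ref{sec:form}, and derive a contradiction. For each large $N$, take the forms $z_i$ chosen above. Let $Z$ be spanned by the $z_i/z_0$, the $u_i$, and all marks $q$, and apply Lemma~\ref{lem:extension}. By Proposition~\ref{prop:chebotarev}, there is a linear form $\Upsilon_0$ on $\Sym^kZ_\C$ whose kernel contains no nonzero exceptional vector.

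\emph{Step 1: a polynomial family of invariant vectors.} For an array $\bq$, put
\[
 \zeta_i=z_i/z_0-tu_i-\sum_j(q_{i,j}-q_{0,j})\in Z\qquad(1\leq i\leq R),
\]
in additive notation. If $\bq$ arises from \eqref{eq:factor}, then $\zeta_i(s)=0$. We seek a form $f$ of degree $k$ in $R$ variables such that $w=f(\zeta_1,\ldots,\zeta_R)$ lies in $T_{k,\C}\cap\ker\Upsilon_0$.

Choose linear forms on $\Sym^jZ$ that cut $T_j$ out of $T_j^+$. It suffices that they annihilate the derivatives of $f$ of order $k-j$, evaluated at $\zeta$, and that $\Upsilon_0(w)=0$. These are at most $c_2kR^{k-1}+1$ linear equations, fewer than the number of coefficients of $f$, by \eqref{eq:RD}. Their entries are polynomials of degree at most $k$ in $t$ and the sums $\sum_jq_{i,j}$.

Draw the entries of $\bq$ independently from $\mu'$. After passing to a subsequence, there is a minor, possibly empty, that is nonzero as a polynomial in $t$ with probability bounded below, while all larger minors vanish identically in $t$ with high probability. Cramer's rule, with one additional column, gives a form $f(t,\bq)$ and a vector $w(t,\bq)$. The latter is a polynomial of degree less than $D$ in $t$ and the sums. It is nonzero with probability bounded below, and it solves the equations with high probability.

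It also solves them with high probability for each of our laws $\E$. Indeed, the value at $\bq$ of a polynomial of degree at most $D$ in the sums is a fixed linear combination of its values at arrays that take at most $D$ entries from $\bq$ and the others from an independent array. By Proposition~\ref{prop:independence}(ii), each such array has a law bounded by a constant times the product law, up to $o(1)$. Apply this to the larger minors.

\emph{Step 2: the relation.} Thus, with high probability, $w(t,\bq)$ is invariant at $s$, and \eqref{eq:reciprocity} applies to it. By Dirichlet's unit theorem, a homomorphism from the multiplicative group of a product of number fields to a complex vector space is a combination of the valuations and the archimedean logarithms.

Apply this first to $E_s$. By \eqref{eq:factor}, the left side of \eqref{eq:reciprocity} has the form of the left side of \eqref{eq:relation}. So does the term of the pole $P_j$, which depends only on $s$ and $j$.

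Next apply it to the algebra $E_g$ of the zero scheme of $g$, and to the homomorphism
\[
 E_g^\times\longrightarrow T_{k,\C}^*,\qquad u\longmapsto\sum_{g(Q)=0}\Phi_Q(u(Q),\cdot).
\]
If a mark $\bp$ is a regular point of the horizontal zero divisor of $g$, let $\psi_{g,\bp}$ be the coefficient of the corresponding valuation. Extend all these linear forms to $\Sym^kZ_\C$.

Away from $W$, the zero divisor of $g$ meets $X_s$ exactly at the $\bp_i$, with multiplicity one. At the primes dividing $W$, the zeros of $g$ are close to $P_j$, and $s$ is close to a fixed point different from $x(P_j)$. Hence the divisor of $s_1-s_2x$ in $E_g$ is $\sum\bp_i$ plus a divisor depending only on $g$ and $t$.

A polynomial of degree at most $D$ in the sums $\sum_jq_{i,j}$ is a sum of symmetric functions of at most $D$ marks. Therefore \eqref{eq:reciprocity} has the form \eqref{eq:relation}, with
$\Psi(g,\bp,\bq)=\pm\psi_{g,\bp}(w(t,\bq))$.

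\emph{Step 3: passage to constants.} Apply Proposition~\ref{prop:rigidity} for $t=1,\ldots,D$. By Fubini's theorem, we can fix an array $\bq$ for which $f(t,\bq)$ is a nonzero polynomial in $t$ solving the equations of Step 1, and for which all $D$ conclusions hold with high probability in $(g,\bp)$.

Let $w$ be the leading coefficient in $t$ of $w(t,\bq)$. Up to sign, it is the leading coefficient of $f$ evaluated at $(u_1,\ldots,u_R)$. Hence $w$ is a nonzero element of $T_{k,\C}\cap\Sym^kZ_{0,\C}=T^0_{k,\C}$, and $\Upsilon_0(w)=0$. In particular, $w$ is not exceptional. Since $w$ is a linear combination of the values $w(t,\bq)$, there are functions $\alpha,\beta,\beta'$ with
\begin{equation}\label{eq:trivial}
 \psi_{g,\bp}(w)=\alpha(\bp)+\beta(g)+\beta'(g)\,\xi(\bp)
\end{equation}
with high probability.

\emph{Step 4: the vector $w$ is exceptional.} For $\fp\in\mathcal P(y)$, let $\varpi_\fp\in E^\times\otimes\C$ have divisor $\fp$ and equal archimedean logarithms. These logarithms are a fixed multiple of $\log\Nm\fp$. Draw $\fp$ with probability proportional to $\log p/p$, and write $\xi(\fp)$ for its size.

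Call a divisor in $|eP_j|$ over $\mathbb F_\fp$ \emph{split} if it is a sum of $e$ distinct marks. The general fibers of the Abel map on $C^{e-2}$ are geometrically irreducible. By the Lang--Weil estimates, split divisors therefore have density $1/e!+o(1)$, and any two points of a random ordered split divisor are asymptotically independent and uniform.

Fix $j$. Suppose that $g$, with pole $P_j$, has split zero divisor $\mathcal D$ modulo $\fp$. The first identity in \eqref{eq:constant}, with $u=\varpi_\fp$, and \eqref{eq:trivial} show that, with high probability, the quantity
\[
 \sum_{\bp\in\mathcal D}\alpha(\bp)-e\,\Phi_{P_j}(\varpi_\fp,w)
\]
is an affine function of $\xi(\fp)$ whose coefficients depend only on $g$. The reductions of $g$ at three different primes are independent and uniform, up to a negligible error. So, for three independent pairs $(\fp,\mathcal D)$, the three values of this quantity lie on one affine function of $\xi$ with high probability. Fix two suitable pairs with different sizes. We obtain a single affine function $A_j$ such that
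\[
 \sum_{\bp\in\mathcal D}\alpha(\bp)=e\,\Phi_{P_j}(\varpi_\fp,w)+A_j(\xi(\fp))
\]
with high probability in $(\fp,\mathcal D)$.

Treat real and imaginary parts separately, and let $\alpha_0(\fp)$ be a median of $\alpha$ on the marks over $\fp$. There is a function bounded by $1$, with mean zero over each $\fp$, whose product with $\alpha-\alpha_0$ is $|\alpha-\alpha_0|$. Apply Lemma~\ref{lem:scales} to the $\sigma$-algebras generated by $\fp$ and by the $e$ ordered points of $\mathcal D$, and test with this function at each point. By pairwise independence, each rescaled term has mean absolute value $O(\delta)\sum\E|Y|+o(1)$. Hence $\alpha(\bp)=\alpha_0(\fp)$ with high probability, and so
\[
 \Phi_{P_j}(\varpi_\fp,w)=\alpha_0(\fp)-A_j(\xi(\fp))/e\qquad(j=0,1).
\]
Subtract these two equations and use the second identity in \eqref{eq:constant}. We find that $\lambda_\fp(w)$ is an affine function of $\log\Nm\fp$ for all but a proportion $o(1)$ of $\mathcal P(y)$. Thus $w$ is exceptional for large $N$, which contradicts Step 3.
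\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)} and \textup{(iii)}]
Put $X=V_\ell A(n)$, so that $X^*(1)=V_\ell A^\vee(-n)$. Complex conjugation has eigenspaces of equal dimension on $X$. The Euler characteristic formula and (i) therefore give $\dim H^1(G_{K,S},X)=[K:\Q]\dim A$.

For $n\geq2$, neither $X$ nor $X^*(1)$ has invariants at a finite place $v$, by Frobenius weights if $v\nmid\ell$ and by Hodge--Tate weights if $v\mid\ell$. Hence $H^1(K_v,X)=0$ for $v\nmid\ell$. For $v\mid\ell$ we have $\operatorname{Fil}^0D_{\mathrm{dR}}(X)=0$, so $H^1_f(K_v,X)=H^1(K_v,X)$ by \cite[Corollary 3.8.4]{BK}. This proves (ii).

The local conditions for $X^*(1)$ are the orthogonal complements of these, and so are zero. By Poitou--Tate duality, $H^1_f(K,X^*(1))$ is dual to a subspace of $H^2(G_{K,S},X)=0$. Since $A^\vee$ is isogenous to $A$, this proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:jannsen}]
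We have $H^1(\overline X,\Ql(r))=V_\ell\operatorname{Pic}^0_X(r-1)$, so Theorem~\ref{thm:main}(i) applies for $r\geq3$. For a curve, the cases $i=0$ and $i=2$ follow from \eqref{eq:soule}.
\end{proof}

\begin{remark}
We prove the case $i=1$ of \eqref{eq:jannsen}, not all of Jannsen's conjecture. The argument needs the fibers of $x$ and the zeros of $g$ to be points, so that Borel's theorem controls their cohomology; it does not treat $i\geq2$. Nor does it treat the other range $i+1>2r$, which contains Leopoldt's conjecture. The groups $H^2(G_{K,S},T_\ell A(n))$ are finite for $n\geq2$ by Theorem~\ref{thm:main}, but the proof gives no bound for their orders. It also does not show that the classes counted in Theorem~\ref{thm:main}(ii) come from algebraic $K$-theory.
\end{remark}

\end{document}
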